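# n or infinitely many closed Reeb orbits on lens spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_k=S^{2n-1}/\mathbb Z_k$ be the standard contact lens space, where $\mathbb Z_k$ acts by scalars. We prove that every nondegenerate Reeb flow on $L_k$ has at least $n$ simple closed orbits if $k\ge4$, and exactly $n$ or infinitely many if $k\geq 4$ is even. No convexity or index assumption is made. We also prove that every Reeb flow, degenerate or not, on a standard contact spherical space form with non-cyclic fundamental group has infinitely many closed orbits. The main tool is a Smith inequality for the deck group of a multiply covered orbit.

## 1. Introduction

Let $\Sigma\subset\mathbb C^n$, $n\ge2$, be a smooth compact strictly star-shaped hypersurface. A *closed characteristic* is the image of a periodic orbit of its Reeb flow. It is *nondegenerate* if no eigenvalue of its linearized Poincaré map is a root of unity. We call $\Sigma$ nondegenerate if all its closed characteristics are.

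If a finite group $K\subset U(n)$ acts freely on the sphere, the contact forms for the standard structure on $S^{2n-1}/K$ correspond to the $K$-invariant hypersurfaces $\Sigma$. Their simple closed Reeb orbits correspond to the $K$-orbits of closed characteristics.

The *$n$-or-$\infty$ conjecture* says that $\Sigma$ has exactly $n$ or infinitely many closed characteristics; see [CGG1]. The lower bound is the multiplicity conjecture, and the upper bound is the contact Hofer–Zehnder conjecture. For $L_k$, the lower bound is also a case of the multiplicity conjecture for prequantization bundles [Li, Conjecture 1.1].

### Previously known results

For $n=2$ the conjecture is a theorem [CGHP, CGHHL2]. Moreover, a closed contact three-manifold with exactly two simple orbits is a sphere or a lens space [CGHHL1]. These proofs use embedded contact homology, which is specific to dimension three. For $n\ge3$, the best results I know are as follows.

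* **Without index assumptions.** A nondegenerate $\Sigma$ has at least two closed characteristics [HL]; see also [AGKM]. A hypersurface with a free cyclic symmetry has at least one invariant closed characteristic [ALM].
* **The lower bound $n$.** Çineli, Ginzburg and Gürel proved it for dynamically convex $\Sigma$ [CGG1], extending work of Long and Zhu [LZ]. For nondegenerate forms it is known if orbits of zero mean index and orbits of certain Conley–Zehnder indices are excluded [GGM, DLLW, AM2, Xi]. It is also known if all mean indices have absolute value at least $1$ [FZ].
* **The upper bound $n$.** It is known if $\Sigma$ is nondegenerate, dynamically convex and centrally symmetric [CGG1]. Without the symmetry, the known bound is $2n-3$ [CGG2]. Exact counts are also known when all indices have the same parity [AM1].

### New results

**Theorem A.** *Let $k\ge4$. Let $\Sigma$ be nondegenerate and invariant under $z\mapsto e^{2\pi i/k}z$, with finitely many closed characteristics.*

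1. *At least $n$ of them are $\mathbb Z_k$-invariant.*
2. *If $k$ is even, there are exactly $n$ closed characteristics.*

Thus, in every dimension, the multiplicity conjecture holds for all nondegenerate forms on $L_k$ with $k\ge4$. The whole $n$-or-$\infty$ conjecture holds for them when $k$ is even.

The next two theorems allow $\Sigma$ to be degenerate.

**Theorem B.** *Suppose that $\Sigma=-\Sigma$ has finitely many closed characteristics. Then at most $n$ of them are both nondegenerate and symmetric ($\gamma=-\gamma$). If there are $n$ such, no other closed characteristic is nondegenerate.*

**Theorem C.** *Let $K\subset U(n)$ be a finite group acting freely on $S^{2n-1}$. The standard contact structure on $S^{2n-1}/K$ has a Reeb flow with finitely many simple closed orbits if and only if $K$ is cyclic.*

The conjecture for the sphere itself remains open. I also do not obtain the lower bound for $k=2,3$, or the upper bound for odd $k$.

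### Method and credits

To decide which multiply covered orbits are bad, Bourgeois and Mohnke [BM, §5] split the kernel and cokernel of the operator of an $m$-fold cover into representations of $\mathbb Z_m$. The invariant part belongs to the underlying orbit. The other parts account for the change of index, and the sign representation accounts for the orientation. We use this splitting in Lemma 8.

First we apply the Smith inequality to the whole variational problem, which splits in a similar way (Lemma 2). When $\Sigma$ is symmetric, the non-invariant parts are themselves variational problems, for orbits that close up only modulo the symmetry. Any excess homology in these twisted problems accumulates under iteration. Finiteness of the orbit set bounds the excess, so the twisted problems have none on long intervals of periods.

Then we apply the splitting to a single orbit (Lemma 8), where it gives the orientation sign and an index formula in the style of Bott [Bo]. The formula has a term proportional to $n$, which forces $n$ orbits.

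Several other ideas are borrowed.

* The generating functions follow Givental [Gi], Granja–Karshon–Pabiniak–Sandon [GKPS] and Allais [Al].
* Playing a Smith inequality against a uniform bound is Shelukhin's strategy [Sh].
* Propagating a maximum to long intervals comes from [CGG1].
* Lemma 3 is modelled on Kislev–Shelukhin [KS], and Lemma 6 on Gromoll–Meyer [GM].
* The last step of §7 is the argument of the terminal lemma [MS].

## 2. A finite-dimensional model

Write $\Sigma=H^{-1}(1)$ with $H$ positively homogeneous of degree $2$. Let $\langle\,,\rangle$ be the real inner product and $\varphi_t$ the flow of $\dot z=i\nabla H(z)$. On $\Sigma$ this is the Reeb flow, up to a constant time change.

**Standing assumptions.** $\Sigma$ has finitely many closed characteristics, with minimal periods $a_i$. (There is at least one, by Rabinowitz's theorem.) A finite cyclic group $\Gamma\subset U(n)$ acts freely on $\Sigma$. We fix a prime $p$ dividing $|\Gamma|$ and let $G\subset\Gamma$ be the subgroup of order $p$. All (co)homology has coefficients in $\mathbb F_p$.

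Put $\mathcal S=\bigcup_i (a_i/|\Gamma|)\mathbb Z$, and let $\delta_0$ be its least positive element. Call $t\in\mathbb R$ *regular* if $t\notin\mathcal S$. If $\varphi_tz=hz$ with $z\ne0$ and $h\in\Gamma$, then $t\in\mathcal S$. If $pt$ is regular, so is $t$.

### 2.1 Generating functions

For $|t|$ less than some $\eta>0$, the map $\varphi_t$ is Lipschitz-close to the identity. It has a $2$-homogeneous generating function $f_t$, defined by
$$\varphi_tz-z=i\nabla f_t(w),\qquad w=\tfrac12(z+\varphi_tz).$$
This function is $C^1$ in $(t,w)$, smooth for $w\neq0$, and invariant under the unitary symmetries of $\Sigma$. We have $f_{-t}=-f_t$ and $\operatorname{Lip}(\nabla f_t)=O(|t|)$. The Hamilton–Jacobi equation gives, for some $\kappa>0$,
$$\partial_tf_t(w)=H(z)\ge\kappa|w|^2. \tag{1}$$

A *chain* consists of a *twist* $h\in\Gamma$, an **even** length $m$, and steps $\mathbf t=(t_1,\dots,t_m)$ with $|t_j|<\eta$. Its *time* is $t=\sum t_j$. It is *uniform* if the steps are equal.

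Consider polygons $z=(z_1,\dots,z_m)\in(\mathbb C^n)^m$, closed up by $z_{m+1}=hz_1$. Let $Uz=(z_2,\dots,z_{m+1})$, and let $E=\operatorname{im}(1+U)$ be the space of midpoint sequences $w=\frac12(z+Uz)$. On $E$ define
$$Q(w)=\tfrac12\sum_{j=1}^m\langle iz_j,z_{j+1}\rangle,\qquad F(w)=\sum_{j=1}^m f_{t_j}(w_j)-Q(w).$$
The form $Q$ depends only on $w$. Indeed, it is diagonal with respect to the eigenspaces of $U$, and
$$Q(w)=\tan(\theta/2)\,|w|^2\quad\text{if } Uw=e^{i\theta}w,\ |\theta|<\pi. \tag{2}$$
Let $P\subset E$ be the sum of the eigenspaces with $\theta\in(-\pi,0]$. Since $U^m=h$ and $m$ is even, $\dim P=nm$. Dimensions of such spaces are real unless stated otherwise.

We have $\nabla Q(w)=-i(Uz-z)$. So $w$ is critical for $F$ exactly when
$$(\nabla f_{t_j}(w_j))_j=-i(Uz-z)+\xi\quad\text{for some }\xi\in E^\perp=\ker(1+U).$$
Replacing $z$ by $z-i\xi/2$ keeps the midpoints and removes $\xi$. The equation then says $z_{j+1}=\varphi_{t_j}z_j$. The same computation applies to the linearization, so
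$$\operatorname{Crit}F\cong\{z_1:\varphi_tz_1=hz_1\},\qquad \ker\operatorname{Hess}F\cong\ker(d\varphi_t(z_1)-h)\quad(z_1\neq0). \tag{3}$$
If $t$ is regular, Euler's identity shows that $0$ is a regular value of $F$ on the unit sphere $S(E)$.

### 2.2 Index and excess

The ring $R=H^*(BG)$ is one-dimensional in each degree. Multiplication by a generator $u\in R^2$ is injective. For $p=2$ we have $R=\mathbb F_2[v]$ and $u=v^2$. Every nonzero homogeneous ideal stable under the Bockstein has the form $R^{\ge j}$.

For any chain put
$$Z=\{F\ge0\},\qquad M=H_G^*(E,E\setminus Z),\qquad \pi:M\to H^*_G(E)=R,\qquad T=\ker\pi.$$
A $G$-invariant complex subspace $V\subset Z$ defines a class $[V]\in M$, the image of its Thom class. Euler classes of complex representations that are free away from $0$ are powers of $u$, up to nonzero scalars, which we suppress. Thus $\pi[V]$ is a power of $u$. Likewise $[V]=u^c[V']$ if $V\subset V'\subset Z$ and $V$ has complex codimension $c$ in $V'$.

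Suppose the time is regular. Put $L=S(E)/G$ and $A=(Z\cap S(E))/G$. The kernel of $R\to H^*(A)$ is $R^{\ge\iota}$ for some $\iota$. Equivalently, the image of $H_*(A)\to H_*(L)$ is $H_{<\iota}(L)$. Define the *index* and the *excess* by
$$\nu=\iota-nm,\qquad e=\dim T.$$
The exact sequences of pairs and Lefschetz duality identify
$$T\cong\operatorname{coker}\big(H^*(L)\to H^*(L\setminus A)\big)\cong\ker\big(H_*(A)\to H_*(L)\big).$$
They also give
$$\pi(M)=R^{\ge\dim E-\iota},\qquad \dim H_*(A)=\iota+e,\qquad \dim H_*(L,A)=\dim E-\iota+e. \tag{4}$$

If $\mathbf t\le\mathbf t'$ componentwise, then $Z\subset Z'$ by (1). This gives a *continuation map* $M\to M'$.

When a chain is deformed with its time staying regular, the pairs $(E,Z)$ form an equivariantly locally trivial family. The groups $M$ then form a local system, and maps defined fibrewise are maps of local systems. In particular, continuation is an isomorphism if $[t,t']\cap\mathcal S=\emptyset$.

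### 2.3 Products

Concatenate a chain $\mathbf t$ of twist $h$ and length $m$ with a chain $\mathbf s$ of twist $1$ and length $m'$. The result is a chain $\mathbf{ts}$ of twist $h$. Mark the data of $\mathbf s$ with a prime and the data of $\mathbf{ts}$ with a double prime.

Adding $((-1)^jc)_j$ to a closed polygon of even length does not change its midpoints. So the second polygon can be made to start where the first ends. Hence
$$E\oplus E'\subset E'',\qquad F''|_{E\oplus E'}=F\oplus F',\qquad Z\times Z'\subset Z''.$$
The cross product, the Thom isomorphism for $E\oplus E'\subset E''$, and enlargement of supports define a product $M\otimes M'\to M''$. It is $R$-bilinear in the graded sense, associative, and compatible with continuation. It satisfies $\pi(xy)=u^c\pi(x)\pi(y)$, where $c$ is the complex codimension of $E\oplus E'$ in $E''$.

**Lemma 1.**

(a) *For a chain of time $\delta\in(0,\delta_0)$, the $R$-module $M$ is free on one generator $y_0$ of degree $\dim E-nm$, and $\nu=e=0$.*

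(b) *Let $\mathbf t$ have regular time $t$, and let $\mathbf 0$ be an untwisted chain with all steps zero. Then $x\mapsto x[P']$ is an isomorphism $M(\mathbf t)\to M(\mathbf{t0})$.*

(c) *Let $\mathbf s$ be untwisted of time $\delta\in(0,\delta_0)$, with $[t,t+\delta]\cap\mathcal S=\emptyset$. Then $x\mapsto xy_0$ is an isomorphism $M(\mathbf t)\to M(\mathbf{ts})$.*

*Proof.* We use the following observation. Let $O\subset O'$ be open sets, and suppose a semiflow preserves both and eventually carries each point of $O'$ into $O$. Then it carries compact subsets of $O'$ into $O$, so the inclusion is a weak equivalence.

(a) Deform to a uniform chain of very small positive time. Then $F\ge0$ on $P$, and $F$ is uniformly concave in the directions of $P^\perp$. Dilating the $P^\perp$-component shows that $E\setminus Z\subset E\setminus P$ is a weak equivalence. So $M$ is free on $y_0=[P]$.

(b) For $w\in E''$, put $\lambda(w)=z_{m+m'+1}-z_{m+1}$. This is well defined because $m'$ is even, and $\ker\lambda=E\oplus E'$. For $c\in\mathbb C^n$, let $\hat c\in E'$ be the constant sequence. The formula for $\nabla Q$ gives
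$$F''(w+\hat c)=F''(w)+\langle i\lambda(w),c\rangle.$$
The semiflow $w\mapsto w-s\,\widehat{i\lambda(w)}$ preserves $\lambda$ and lowers $F''$ by $s|\lambda|^2$. So the support $Z''$ may be replaced by $Z''\cap\ker\lambda=\{F\oplus F'\ge0\}$.

It remains to compare $\{F\oplus F'<0\}$ with $(E\oplus E')\setminus(Z\times P')$, where $F'=-Q'$. Shrinking the $P'$-component retracts both sets onto their intersections with $E\oplus P'^\perp$. There the observation applies to dilation of the $P'^\perp$-component.

(c) Deform $\mathbf s$ as in (a). The map becomes the isomorphism in (b), followed by continuation across an interval of regular times. ∎

Chains of given twist, length and time form a convex set. So do pairs $\mathbf t\le\mathbf t'$ with given times. By (b), appending $\mathbf 0$ preserves $T$ and raises $\iota$ by $nm'$. Hence $\nu$ and $e$ depend only on $(h,t)$. The same holds for $M$, $T$ and the continuation maps, up to isomorphism and a degree shift.

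We write $\nu_h(t)$, $e_h(t)$, $M_h(t)$ and $T_h(t)$. The functions $\nu_h$ and $e_h$ are locally constant off $\mathcal S$, and $\nu_h$ is nondecreasing.

For $h=1$ we have $\dim E=2n(m-1)$. Reversing polygons turns the function of the uniform chain of time $-t$ into $-F$. By the first formula in (4), the two values of $\iota$ add up to $\dim E$. Therefore
$$\nu_1(t)+\nu_1(-t)=-2n. \tag{5}$$

## 3. Estimates for the excess

The first lemma is a Smith inequality, for a decomposition that resembles the Bourgeois–Mohnke splitting.

**Lemma 2.** *If $pt$ is regular and $h\in\Gamma$, then*
$$e_{h^p}(pt)-\sum_{g\in G}e_{hg}(t)\ \ge\ \Big|\nu_{h^p}(pt)-\sum_{g\in G}\nu_{hg}(t)\Big|.$$

*Proof.* Take the uniform chain of twist $h^p$, time $pt$ and length $pm$, with $m$ even. The unitary map $\rho=h^{-1}U^m$ satisfies $\rho^p=1$, preserves $F$ and commutes with $G$.

On each joint eigenspace of $\rho$ and $G$, the group $G$ acts by a faithful character. So $\rho$ agrees there with exactly one $g\in G$. Thus
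$$E=\bigoplus_{g\in G}E^g,\qquad E^g=\ker(\rho-g).$$
The summand $E^g$ is the space of the uniform chain of twist $hg$, time $t$ and length $m$. The restriction of $F$ to it is $p$ times the function of that chain.

The fixed set of $\rho$ in $L$ is $\bigsqcup_gS(E^g)/G$. Apply the Smith inequality [Br, Ch. III],
$$\dim H_*(X,Y)\ge\dim H_*(X^\rho,Y^\rho),$$
to $(A,\emptyset)$ and $(L,A)$. By (4) we obtain $e\pm\iota\ge\sum_g(e_g\pm\iota_g)$, where the subscript refers to $E^g$. This is the claim. ∎

**Lemma 3.** *Let $0<\delta<\delta_0$. Suppose that $t-\delta$ is regular and $[t,t+\delta]\cap\mathcal S=\emptyset$. Put*
$$d=2n-\nu_1(t)+\nu_1(t-\delta).$$
*Then $u^{n+1}T_h(t)=0$ for all $h$. If $p=2$, then $d\ge0$ and $v^dT_h(t)=0$.*

Every regular $t$ admits such a $\delta$, so the first conclusion holds at all regular times.

*Proof.* Choose $y_+\in M_1(t)$ and $y_-\in M_1(\delta-t)$ with $\pi(y_\pm)\ne0$. Take them of least degree if $p=2$, and of least even degree if $p$ is odd. Then $\pi(y_-y_+)\ne0$. By Lemma 1(a), $y_-y_+=\sigma y_0$ with $0\neq\sigma\in R$.

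For $p=2$, formulas (4) and (5) give
$$\deg\sigma=-\nu_1(t)-\nu_1(\delta-t)=d.$$
For odd $p$, the degree of $\sigma$ is even and at most $d+2$. Since $d\le2n$, in both cases $\sigma$ divides $u^{n+1}$.

Let $x\in T_h(t)$. Then $xy_-\in T_h(\delta)=0$. So $(\sigma x)y_0=(xy_-)y_+=0$, and $\sigma x=0$ by Lemma 1(c). ∎

**Lemma 4.** *Let $C=4\pi/\kappa$. If $t,t'$ are regular and $t'\ge t+C$, then $\nu_h(t')>\nu_h(t)$, and the continuation map $M_h(t)\to M_h(t')$ kills $T_h(t)$.*

*Proof.* Let $\mathbf s$ be a uniform untwisted chain of time $t'-t$ and length $m'\ge8$. Let $V$ be the sum of $P'$ and the eigenspaces with $\theta=2\pi/m'$ and $\theta=4\pi/m'$. Since $\tan(2\pi/m')\le\kappa C/m'$, formulas (1) and (2) give $V\subset Z'$. Hence $[P']=u^{2n}[V]$ in $M(\mathbf s)$.

By Lemma 1(b), continuation from $\mathbf{t0}$ to $\mathbf{ts}$ is identified with $x\mapsto(u^{2n}x)[V]$. This kills $T_h(t)$ by Lemma 3. Also, $\pi(x)\ne0$ implies $\pi(x[V])\ne0$. Comparing degrees in (4) gives $\nu_h(t')\ge\nu_h(t)+4n$. ∎

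## 4. Long intervals without twisted excess

Fix $h$ and consider uniform chains of a large length $m$. By (1), the sets $A_t\subset L$ are the sublevel sets of the function $\tau$ defined implicitly by $F_{\tau(w)}(w)=0$. This function is $C^1$, and smooth near its critical points.

By (3), the critical set at a level $t>0$ is $\{z\in\Sigma:\varphi_tz=hz\}/G$, a finite union of circles. Write $t\pm$ for regular times just above and below $t$. The group $H_*(A_{t+},A_{t-})$ is the direct sum of the *local homologies* of these circles, that is, of the homologies of their Conley indices.

Along a nondegenerate closed characteristic, the kernel in (3) is spanned by the radial and flow directions. The circle is then Morse–Bott. Its negative bundle for $\tau$ is the positive bundle of $\operatorname{Hess}F$. Write the rank of this bundle as $nm+\mu$.

Call the circle *visible* if the bundle is $\mathbb F_p$-orientable, which is automatic for $p=2$. A visible circle has local homology $\mathbb F_p$ in degrees $nm+\mu$ and $nm+\mu+1$. A Morse–Bott circle that is not visible has zero local homology.

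Both $\mu$ and visibility are independent of the chain. Deforming the steps at fixed time keeps the nullity constant, so it changes neither. Appending $\mathbf0$ raises $\dim E$ by $2nm'$ and keeps the nullity. The restriction to $E\oplus E'$ shows that the maximal dimensions of nonnegative and of nonpositive subspaces of the Hessian each rise by at least $nm'$. So each rises by exactly $nm'$, and a maximal nonnegative bundle changes by the trivial summand $P'$.

**Lemma 5.** *Suppose $t>0$ and $e_h(t\pm)=0$. Then $H_{nm+j}(A_{t+},A_{t-})$ is one-dimensional for $\nu_h(t-)\le j<\nu_h(t+)$ and zero otherwise.*

*If moreover $\Sigma$ is nondegenerate, at most one circle at level $t$ is visible. If there is one, it has $\mu=\nu_h(t-)$ and $\nu_h$ jumps by $2$. Otherwise $\nu_h$ does not jump.*

*Proof.* We have $H_*(A_{t\pm})=H_{<\iota_\pm}(L)$, which gives the first claim. If $\iota_+-\iota_-\ge3$, cap product with $u$ is nonzero on the quotient of these two groups. But it vanishes on the local homology of a circle. So the jump is at most $2$, and the rest follows. ∎

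**Lemma 6.** *Suppose that $\Sigma$ is nondegenerate or that $\Gamma=G$. Then $e(t)=\sum_{h\in\Gamma}e_h(t)$ is bounded over regular $t>0$.*

*Proof.* Let $k_h(s)$ be the dimension of the kernel of $M_h(s-)\to M_h(s+)$. By Lemma 4, $e_h(t)$ is at most the sum of $k_h(s)$ over $s\in\mathcal S\cap[t,t+C+1]$. The number of terms is bounded. The exact sequence of a triple and duality give
$$k_h(s)\le\dim H_*(A_{s+},A_{s-})$$
for any admissible length $m$. If $\Sigma$ is nondegenerate, the right side is at most twice the number of closed characteristics.

Now let $\Gamma=G$. By Lemma 2 it suffices to bound $e_1$, and hence $k_1(s)$ for periods $s>0$. Let $\Pi$ be the finite set of numbers $ja_i$, where $j\geq1$ is the order of a root of unity that is an eigenvalue of $d\varphi_{a_i}$ along the $i$-th characteristic.

Let $s_0$ be the least common multiple of those elements of $\Pi$ of which $s$ is an integer multiple. Then $s=bs_0$ with $b\in\mathbb N$, and $s_0$ takes only finitely many values. The maps $\varphi_s$ and $\varphi_{s_0}$ have the same fixed points. At these points, $\ker(d\varphi_s-1)=\ker(d\varphi_{s_0}-1)$.

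Fix a length $m_0$ for each $s_0$, with data $L_0$ and $\tau_0$, and use length $bm_0$ for $s$. The fixed space of the shift $U^{m_0}$ gives a copy of $L_0$ in $L$, on which $\tau=b\tau_0$. This copy contains the critical set at level $s$. By symmetry, the normal derivative of $\tau$ vanishes along $L_0$. By (3), the normal Hessian is nondegenerate along the critical set.

Apply the Morse lemma with parameters and the Thom isomorphism. The local homology of each circle for $\tau$ is, up to a shift, its local homology for $\tau_0$ with coefficients in one of the two sign local systems near that circle. There are finitely many such groups, and each is finite-dimensional. ∎

**Proposition 7.** *Under the hypothesis of Lemma 6, there is an open interval $I\subset(0,\infty)\setminus\mathcal S$ such that for all $j\ge1$ and all regular $t\in I_j:=p^jI$:*

1. *$e(t)$ is the maximum of $e$ over positive regular times;*
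2. *$e_h(t)=0$ if $h$ is not a $p$-th power in $\Gamma$;*
3. *$\nu_{h^p}(t)=\sum_{g\in G}\nu_{hg}(t/p)$ for all $h\in\Gamma$.*

*Proof.* Choose $I$ on which the bounded integer-valued function $e$ is maximal. The homomorphism $h\mapsto h^p$ has kernel $G$. Summing Lemma 2 over $\Gamma/G$ gives
$$e(t)\ \ge\sum_{h\text{ a }p\text{-th power}}e_h(t)\ \ge\ e(t/p).$$
By induction on $j$, the right side is maximal for regular $t\in I_j$. So both inequalities are equalities, and the left side of each inequality in Lemma 2 vanishes. This gives all three claims. ∎

The lengths of the intervals $I_j$ tend to infinity. A generator of $\Gamma$ is never a $p$-th power, so item 2 applies to it.

## 5. Proofs of Theorems C and B

**Proof of Theorem C.** A cyclic $K$ is diagonalizable, so it preserves an irrational ellipsoid, which has $n$ closed characteristics.

Conversely, let $K\ne1$ preserve a hypersurface $\Sigma$ with finitely many closed characteristics. A nontrivial finite group acting freely and linearly on a sphere has nontrivial centre. For even order it contains $-1$; for odd order this follows from the classification in [Wo, Ch. 5]. Let $\Gamma=G$ be a central subgroup of prime order, with generator $h$.

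By Lemma 4, $\nu_h$ jumps at some point $t$ of a long interval $I_j$. By Proposition 7 and Lemma 5, $H_*(A_{t+},A_{t-})$ is nonzero and has dimension at most one in each degree.

Since $G$ is central, $K$ acts on $L$ and preserves $\tau$. It permutes the critical circles at level $t$, and circles in one $K$-orbit have isomorphic graded local homology. Hence a circle with nonzero local homology is $K$-invariant.

The preimage of this circle in $\Sigma$ is a single closed characteristic, because $\varphi_t=h$ on it and $h$ generates $G$. The group $K$ acts freely on this characteristic by time shifts. So $K$ is cyclic. ∎

We shall use the following standard recurrence fact. Given finitely many real numbers $\alpha_i$ and $\varepsilon>0$, the set of $t$ for which every $t\alpha_i$ is within $\varepsilon$ of $\mathbb Z$ has bounded gaps. This holds both for real $t$ and for integer $t$.

**Proof of Theorem B.** Take $\Gamma=G=\{\pm1\}$. Let $r$ be the number of symmetric nondegenerate closed characteristics. Let $r_h(t)$ be the number of those on which $\varphi_t=h$, and put $J_h(t)=\nu_h(t+)-\nu_h(t-)$. We claim that
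$$J_h(t)\ge2r_h(t)\qquad\text{for } t\in I_j,\ j\ge0,\ h=\pm1. \tag{6}$$

For $j=0$ both sides vanish. For $j\ge1$ and $h=-1$, Proposition 7(2) and Lemma 5 show that $J_{-1}(t)$ is the total dimension of the local homology at level $t$. This is at least $2r_{-1}(t)$.

For $h=1$, Proposition 7(3) gives $J_1(t)=J_1(t/2)+J_{-1}(t/2)$. On a symmetric characteristic, $-1$ acts as the shift by half the period, so $r_1(t)=r_1(t/2)+r_{-1}(t/2)$. Now (6) follows by induction on $j$.

Fix $0<\varepsilon<\delta_0/5$. By recurrence there is a time $t_*$ at distance less than $\varepsilon$ from a multiple of every $a_i$, with $[t_*-\varepsilon,t_*+\varepsilon]\subset I_j$ for some $j\ge1$. The choice of $\varepsilon$ ensures that
$$\mathcal S\cap[t_*-4\varepsilon,t_*+4\varepsilon]\subset(t_*-\varepsilon,t_*+\varepsilon).$$
Apply Lemma 3 with $t=t_*+\varepsilon$ and $\delta=2\varepsilon$. Together with (6), it gives $0\le d\le2n-2r$. Hence $r\le n$.

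Suppose $r=n$. Then $d=0$, so $T_h(t_*+\varepsilon)=0$ for both values of $h$. By Proposition 7(1), $e$ vanishes at all positive regular times.

By Lemma 5, the local homology for $h=1$ at the levels in $(t_*-\varepsilon,t_*+\varepsilon)$ then has total dimension $2n$. Every nondegenerate closed characteristic, taken modulo $\pm1$, contributes $2$ to this total. The $n$ symmetric ones exhaust it. ∎

## 6. Index and orientation of iterates

From now on $\Sigma$ is nondegenerate, and $\Gamma$ is the group of scalar $q$-th roots of unity, with $q\ge3$. Put
$$\beta(s)=\tfrac12-\{s\},$$
where $\{s\}$ is the fractional part. Then $\beta(-s)=-\beta(s)$ for $s\notin\mathbb Z$, and
$$\sum_{j=0}^{l-1}\beta(s+j/l)=\beta(ls). \tag{7}$$

Let $\gamma$ be a $\Gamma$-invariant closed characteristic of minimal period $a$. Then $\varphi_{a/q}=g$ on $\gamma$ for some generator $g$ of $\Gamma$. For each $l\ge1$ prime to $q$, the characteristic $\gamma$ gives a critical circle of twist $g^l$ at level $la/q$. Denote its index $\mu$ by $\mu(\gamma,l)$.

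**Lemma 8.**

(a) *Write $g^l=e^{2\pi i\theta}$. Then*
$$\mu(\gamma,l)=l\Delta_\gamma+c_\gamma+2n\beta(\theta)+\sum_\alpha c_{\gamma,\alpha}\,\beta(l\alpha),$$
*where $\alpha$ runs over a finite set of irrational numbers. This set and the real constants do not depend on $l$.*

(b) *Let $q$ be odd. Either all these circles are visible, or exactly those with $l$ odd are.*

In the second case of (b), we call $\gamma$ *alternating*.

*Proof.* (a) Use the uniform chain of length $m=lm_0$, with $m_0$ even and fixed. Since $g^l\ne1$, the operator $1+U$ is invertible and $\dim E=2nm$. The Hessian $\mathcal H$ of $F$ at a point of the circle has nullity $2$. Therefore
$$\mu(\gamma,l)=\tfrac12\operatorname{sign}\mathcal H-1.$$

The deck transformation $\rho=g^{-1}U^{m_0}$ preserves $F$, fixes the critical point, and satisfies $\rho^l=1$. Its $\omega$-eigenspace in $E\otimes_{\mathbb R}\mathbb C$ consists of the sequences with $w_{j+m_0}=\omega gw_j$, where $\omega$ acts through the new scalars.

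On this eigenspace, $\mathcal H$ is $l$ times a Hermitian form $\mathcal H_\omega$ in $w_1,\dots,w_{m_0}$. The form $\mathcal H_\omega$ does not depend on $l$. It is defined and continuous for all $\omega\in S^1\setminus\{g,\bar g\}$. With $S(s)=\operatorname{sign}\mathcal H_{\exp(2\pi is)}$, we get
$$\operatorname{sign}\mathcal H=\sum_{j=0}^{l-1}S(j/l).$$

The computation leading to (3) gives $\ker\mathcal H_\omega\cong\ker(g^{-1}d\varphi_{a/q}-\omega)$. Also $(g^{-1}d\varphi_{a/q})^q=d\varphi_a$. By nondegeneracy, $\mathcal H_\omega$ is therefore singular only at $\omega=1$ and at finitely many points $e^{2\pi i\alpha}$ with $\alpha$ irrational. Complex conjugation gives $S(s)=S(-s)$, so the one-sided limits of $S$ at $0$ agree.

It remains to find the jumps at $g$ and $\bar g$. These points are distinct because $q\ge3$. Split $\mathbb C^n\otimes_{\mathbb R}\mathbb C$ into the $\pm i$-eigenspaces of the original complex structure. By (2):

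* on the $+i$ part, the eigenvalues $\lambda$ of $U$ are the $m_0$-th roots of $\omega g$, and the coefficient of $-Q$ is $-\tan(\frac12\arg\lambda)$;
* on the $-i$ part, they are the $m_0$-th roots of $\omega\bar g$, and the coefficient is $+\tan(\frac12\arg\lambda)$.

Each eigenvalue has complex multiplicity $n$. As $\omega$ passes $\bar g$ counterclockwise, one $n$-dimensional diagonal block of $\mathcal H_\omega$ tends to $-\infty$ and returns from $+\infty$. All other blocks converge.

The complementary diagonal block converges to the form on $\operatorname{im}(1+U)$. As in (3), the kernel of that form is $\ker(g^{-1}d\varphi_{a/q}-\bar g)$, which is zero. So the signature jumps by $+2n$ at $\bar g$. In the same way it jumps by $-2n$ at $g$.

Let $j_\alpha$ denote the jump of $S$ at $\alpha\in\mathbb R/\mathbb Z$, and $\bar S$ the mean of $S$. Away from the exceptional points,
$$S(s)=\bar S+\sum_\alpha j_\alpha\,\beta(s-\alpha).$$
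The only exceptional point of the form $j/l$ is $0$. By (7),
$$\operatorname{sign}\mathcal H=l\bar S+S(0)-S(0+)-\sum_\alpha j_\alpha\,\beta(l\alpha).$$
The jumps at $\bar g$ and $g$ together contribute $4n\beta(\theta)$. This proves (a).

(b) This is the argument of [BM, Theorem 3]. Since $|G|$ is odd, we can test orientability over $\gamma$ instead of $\gamma/G$.

The shift $U$ preserves $F$ and covers the time shift by $a/(qm_0)$ on $\gamma$. On orientations of the positive bundle, it agrees with transport along that short arc up to a constant sign. As $m_0$ is even, the monodromy around $\gamma$ is the action of $U^{qm_0}=\rho^q$.

The determinant of $\rho$ on the positive space is $-1$ raised to the multiplicity of the sign representation. That multiplicity is zero for odd $l$. For even $l$ it is the positive index of $\mathcal H_{-1}$, which does not depend on $l$. ∎

## 7. Proof of Theorem A

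Let $\gamma_1,\dots,\gamma_r$ be the $\Gamma$-invariant closed characteristics, with periods $a_i$ and generators $g_i$ as in §6. Let $h=e^{2\pi i\theta}$ generate $\Gamma$. The critical circles of twist $h$ come exactly from the pairs $(\gamma_i,l)$ with $g_i^l=h$. By Lemma 4, $r\ge1$.

The levels of the visible circles of $\gamma_i$ form a progression
$$\mathcal P_i=\{(\theta_i+j)b_i: j=0,1,2,\dots\},\qquad \theta_i=\theta_i(h)\in(0,1)\cap\mathbb Q.$$
Here we take $p=2$ whenever $q$ is even, so that all circles are visible and $b_i=a_i$. For odd $q$, Lemma 8(b) gives $b_i=2a_i$ if $\gamma_i$ is alternating, and $b_i=a_i$ otherwise. In all cases $b_i$ does not depend on $h$, and $\theta_i(h^{-1})=1-\theta_i(h)$.

**Proposition 9.** *For every generator $h=e^{2\pi i\theta}$ of $\Gamma$,*
$$\sum_{i=1}^r\beta(\theta_i(h))=n\,\beta(\theta). \tag{8}$$

*Proof.* **Step 1: the progressions are disjoint.** If two of them meet, their differences are commensurable, so they meet in an infinite progression. They then meet in some $I_j$ with $j\ge1$. This contradicts Proposition 7(2) and Lemma 5.

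Let $N(t)$ be the number of points of $\bigcup\mathcal P_i$ below $t$, and put $D=\sum_i1/b_i$. For $t>0$ outside the progressions,
$$N(t)=Dt+\sum_i\beta(\theta_i)+\sum_i\beta(t/b_i-\theta_i). \tag{9}$$
For $t\in\mathcal P_i$, the same formula holds with the $i$-th term of the last sum replaced by $-\frac12$.

**Step 2: the visible circle at level $t$ has $\mu=2N(t)$.** By Lemma 5, $\nu_h-2N$ is constant on the regular points of each $I_j$ with $j\geq1$. So $\mu-2N$ takes the same value on all visible circles with level in $I_j$.

Let $d_i(s)$ be the integer $\mu-2N$ at the level $(\theta_i+s)b_i$, for $s=0,1,2,\dots$. By Lemma 8 and (9), $d_i$ is an affine function of $s$ plus a finite linear combination of terms $\beta(s\alpha'+\alpha'')$. None of the arguments $s\alpha'+\alpha''$ is ever an integer. For the terms from Lemma 8 this follows from irrationality, and for those from (9) it follows from Step 1.

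Since $d_i$ is constant on arbitrarily long runs, its linear part vanishes. Fix $s_0$. Recurrence, continuity of $\beta$ off $\mathbb Z$, and integrality of $d_i$ show that $\{s:d_i(s)=d_i(s_0)\}$ has bounded gaps. So every value of every $d_i$ is attained in every sufficiently long $I_j$. Hence $\mu-2N$ equals one constant $c$ on all visible circles.

The visible circles thus have $\mu=c,\,c+2,\,c+4,\dots$ in order of level. For $0<\delta<\delta_0$ and large regular $t$, the lowest nonzero degree of $H_*(A_t,A_\delta)$ is therefore $nm+c$. If $t\in I_j$, then $e_h(t)=e_h(\delta)=0$, and this group equals $H_{<\iota}(L)/H_{<nm}(L)$. Its lowest nonzero degree is $nm$. So $c=0$.

**Step 3: averaging.** The function $Y(t)=N(t)-Dt$ is bounded. By (9), its time average is $\sum_i\beta(\theta_i)$. It has slope $-D$ and jumps by $1$ at each visible level. Hence, for regular $t'>0$,
$$Y(t')^2-Y(0)^2=\sum_{t\in\bigcup\mathcal P_i,\ t<t'}\big(2Y(t)+1\big)-2D\int_0^{t'}Y\,dt .$$
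Divide by $Dt'$ and let $t'\to\infty$. The average of $2Y+1$ over the visible levels is $2\sum_i\beta(\theta_i)$.

By Step 2, $2Y=\mu-2Dt$ at these levels. This quantity is bounded, so on $\mathcal P_i$ the term $2Dt$ cancels the linear term in Lemma 8. By Weyl equidistribution, each term $\beta(l\alpha)$ has average zero along $\mathcal P_i$. So the average of $2Y$ over $\mathcal P_i$ is $c_{\gamma_i}+2n\beta(\theta)$.

The progression $\mathcal P_i$ makes up the fraction $1/(Db_i)$ of all visible levels. Therefore
$$2\sum_i\beta(\theta_i(h))-2n\beta(\theta)=1+\sum_i\frac{c_{\gamma_i}}{Db_i}.$$
The right side does not depend on $h$. The left side changes sign when $h$ is replaced by $h^{-1}$. So both sides vanish. ∎

**Proof of Theorem A for even $k\ge4$.** Take $q=k$, $p=2$ and $h=e^{2\pi i/k}$. Each $\theta_i$ lies in $\{\frac1k,\dots,\frac{k-1}k\}$, so $\beta(\theta_i)\le\frac12-\frac1k$. By (8),
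$$n\big(\tfrac12-\tfrac1k\big)\le r\big(\tfrac12-\tfrac1k\big).$$
Since $k>2$, we get $r\ge n$. These $r$ characteristics are $\mathbb Z_k$-invariant, hence symmetric. By Theorem B, $r=n$ and there is no other closed characteristic.

**Proof of Theorem A for odd $k\ge5$.** Choose a prime power $q\ge5$ dividing $k$, and let $p$ be its prime. Put $\zeta=e^{2\pi i/q}$. For $b\in(\mathbb Z/q)^\times$, define a function on $(\mathbb Z/q)^\times$ by $B_b(j)=\beta(bj/q)$. Take $h=\zeta^j$.

* If $\gamma_i$ is not alternating and $g_i^{b}=\zeta$, then $\beta(\theta_i)=B_b(j)$.
* If $\gamma_i$ is alternating and $g_i^{2b}=\zeta$, its visible circles have $l\equiv2bj+q\pmod{2q}$. By (7), $\beta(\theta_i)=\beta(bj/q+\frac12)=B_{2b}(j)-B_b(j)$.

Thus (8) expresses $nB_1$ as a sum of $r$ functions, each of the form $B_b$ or $B_{2b}-B_b$.

For an odd Dirichlet character $\chi$ modulo $q$,
$$\sum_j\chi(j)B_b(j)=\bar\chi(b)\,L(0,\chi).$$
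It is classical that $L(0,\chi)\ne0$ for odd primitive $\chi$ [Wa, Ch. 4]. Since $q$ is a prime power, an imprimitive odd character has the same $L$-function as the primitive character inducing it. So a relation $\sum_b n_bB_b=0$ forces $\sum_bn_b\bar\chi(b)=0$ for all odd $\chi$. Equivalently, $n_b=n_{-b}$ for all $b$.

Hence $\Lambda(\sum_b n_bB_b)=n_1-n_{-1}$ is a well-defined linear functional on the span of the $B_b$. We have $\Lambda(B_b)\le1$. Also $\Lambda(B_{2b}-B_b)\le1$, because the value $2$ would require $2b\equiv1$ and $b\equiv-1$, that is, $q=3$. Applying $\Lambda$ to (8) gives $r\ge n$.

Finally, $e^{2\pi i/k}\gamma_i$ is a $\Gamma$-invariant characteristic with the same progression as $\gamma_i$. By Step 1 it equals $\gamma_i$. So all the $\gamma_i$ are $\mathbb Z_k$-invariant. ∎
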